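\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}
\DeclareMathOperator*{\mean}{mean}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Id}{\mathrm I}
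\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm dx}

\begin{document}

\title[The sharp range for the boundary Harnack inequality]
{The sharp range for the boundary Harnack inequality under nonuniform and coarse ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J70, 35B45, 31B25, 35B27}
\keywords{Nonuniformly elliptic equations, coarse ellipticity, boundary Harnack inequality, Carleson estimate, John domains}

\begin{abstract}
We determine when the boundary Harnack inequality holds for symmetric divergence form equations in dimension $n\geq3$ whose coefficients are controlled on a single cube, with no uniformity in location or scale. If $|a|\in\mathrm L^p$ and $|a^{-1}|\in\mathrm L^q$, it holds under a local John condition whenever $1/p+1/q<1/(n-1)$. For all other exponents it fails, even for scalar coefficients in a half-space. The threshold is exactly one half of the threshold for the interior Harnack inequality. Under the coarse ellipticity condition of Armstrong, Avelin, Kuusi and Turpeinen, whose interior theory requires a parameter $\theta$ to be positive, boundary Harnack holds if and only if $\theta\geq1/2$. For $\theta>1/2$ the optimal constant is $\exp(C\Theta^{1/(4\theta-2)})$, where $\Theta$ is the coarse ellipticity ratio. When the ratio is at most $K$ on all cubes, and in particular for uniformly elliptic equations, the optimal constant is $\exp(C\sqrt K\log(2K))$. The results apply at large scales to degenerate stationary random media.
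\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The boundary Harnack inequality asserts that two positive solutions of an elliptic equation which vanish on the same portion of the boundary do so at comparable rates. We study this property for
\begin{equation}\label{eq:equation}
 -\operatorname{div}(a\nabla u)=0,
\end{equation}
with a symmetric measurable matrix $a$ that need be neither bounded nor uniformly positive.

In the interior, the corresponding question is settled. Harnack's inequality holds if $|a|\in\mathrm L^p$, $|a^{-1}|\in\mathrm L^q$ and $1/p+1/q<2/(n-1)$ \cite{Tr,BS}. More generally, it holds if the coarse ellipticity ratio of one cube is finite, and the ranges of exponents are optimal \cite{AAKT}. At the boundary, Nystr\"om \cite{N} proved comparison under the stronger hypothesis that the coarse ratio is bounded over all cubes. That hypothesis does not follow from finite moments. It also fails almost surely for the simplest degenerate random media, such as a checkerboard with independent, identically distributed, unbounded conductivities.

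We show that no uniformity is needed, but that the boundary inequality has a critical exponent of its own. Theorems~\ref{thm:coarse}--\ref{thm:uniform} prove the inequality. Theorem~\ref{thm:sharp} shows that their ranges, and the growth of their constants, cannot be improved.

\subsection{Assumptions on the coefficients}

Let $n\geq3$. Cubes are axis-parallel, $\ell(Q)$ is the side of $Q$, $\tau Q$ is its concentric dilate, and $Q_R(z)=z+(-R,R)^n$. We write $Q_R=Q_R(0)$. The matrix $a$ is symmetric and positive definite almost everywhere in an open cube $Q$, and
\begin{equation}\label{eq:basic}
 \tr a,\ \tr a^{-1}\in\mathrm L^1(Q).
\end{equation}
Put $\cE_U(f,g)=\int_Ua\nabla f\cdot\nabla g\dx$ and $\cE_U(f)=\cE_U(f,f)$. For open $U\subset Q$, the completion of $C_0^\infty(U)$ under $\cE_U^{1/2}$ is denoted by $\cV_0(U)$. It embeds in $W^{1,1}_0(U)$, see \cite[Subsection 2.2]{N}.

Split each triadic subcube $x+(0,h)^n$ of $Q$, with $h=3^{-k}\ell(Q)$, into the $n!$ simplices $x+\{0<y_{\pi(1)}<\dots<y_{\pi(n)}<h\}$. This gives a triangulation $\cT_k=\cT_k(Q)$. The coarse matrices of a simplex $T$ are defined by
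\begin{align}
 a_Te\cdot e&=\min\bigl\{|T|^{-1}\cE_T(f):f-e\cdot x\in\cV_0(T)\bigr\},\label{eq:upper}\\
 a_{*,T}^{-1}e\cdot e&=\sup_f\fint_T\bigl(2e\cdot\nabla f-a\nabla f\cdot\nabla f\bigr)\dx,\label{eq:lower}
\end{align}
the supremum being over smooth functions of finite energy. They satisfy
\begin{equation}\label{eq:averages}
 a_T\leq\fint_Ta\dx,\qquad a_{*,T}^{-1}\leq\fint_Ta^{-1}\dx.
\end{equation}
With operator norms and arithmetic means, set
\begin{equation}\label{eq:XY}
 X_k=3^{-ks}\Bigl(\mean_{T\in\cT_k}|a_T|^p\Bigr)^{1/(2p)},\qquad
 Y_k=3^{-kt}\Bigl(\mean_{T\in\cT_k}|a_{*,T}^{-1}|^q\Bigr)^{1/(2q)}.
\end{equation}
The tuple $(p,q,s,t)$ is \emph{admissible} if
\begin{equation}\label{eq:theta}
 1<p,q<\infty,\qquad s,t>0,\qquad
 \theta:=1-s-t-\frac{n-1}2\Bigl(\frac1p+\frac1q\Bigr)>0.
\end{equation}
The coarse ellipticity ratio of \cite{AAKT} is then given by
\[
 \Theta_a(Q)^{1/2}=(1-3^{-s})(1-3^{-t})\Bigl(\sum_{k\geq0}X_k\Bigr)\Bigl(\sum_{k\geq0}Y_k\Bigr).
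\]
It is at least one \cite{AAKT}. By \eqref{eq:averages} and Jensen's inequality it is at most
\begin{equation}\label{eq:momentproduct}
 \mathcal K_a(Q)=\Bigl(\fint_Q|a|^p\dx\Bigr)^{1/p}\Bigl(\fint_Q|a^{-1}|^q\dx\Bigr)^{1/q}.
\end{equation}
We also use \eqref{eq:XY}, \eqref{eq:momentproduct} and the formula for $\theta$ when $s=t=0$. In that case infinite exponents are allowed, with the usual meaning.

\subsection{Energy solutions and boundary values}

Let $\Om\subset\R^n$ be open and put $D=\Om\cap Q$. We write $f\in\cV(\Om,Q)$ if, for every cube $Q'\Subset Q$, there are $\varphi_i\in C_0^\infty(\Om)$ with $\varphi_i\to f$ in $W^{1,1}(Q')$ and $\cE_{Q'}(\varphi_i-f)\to0$. Such functions vanish almost everywhere on $Q\setminus D$. The space $\cV(Q)=\cV(\R^n,Q)$ carries no boundary condition.

We denote by $\cP(\Om,Q)$ the set of $u\in\cV(\Om,Q)$ which are positive almost everywhere in $D$ and satisfy $\cE_Q(u,\varphi)=0$ for all $\varphi\in C_0^\infty(D)$. These are the positive solutions of \eqref{eq:equation} that vanish on $\partial\Om\cap Q$. The class contains the positive solutions with zero local energy boundary values in the sense of \cite{N}. A \emph{subsolution in $Q$} is a function $f\in\cV(Q)$ with $\cE_Q(f,\varphi)\leq0$ for all nonnegative $\varphi\in C_0^\infty(Q)$.

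\subsection{Geometric assumptions}

We use a local John condition and assume nothing about the complement of $\Om$. Except in Section~\ref{sec:examples}, distances are measured in the maximum norm.

\begin{defn}\label{def:access}
Let $J\geq1$ and $0<\tau<\tau'<1$. The set $\Om$ is \emph{accessible in $Q$ with data} $\mathbf g=(J,\tau,\tau')$ if there is $x_0\in D$ with the following property. For every $x\in\Om\cap\tau'Q$ there is a $J\ell(Q)$-Lipschitz path $\gamma\colon[0,1]\to D$ such that
\[
 \gamma(0)=x,\qquad\gamma(1)=x_0,\qquad\dist(\gamma(\sigma),\partial D)\geq\sigma\ell(Q)/J.
\]
We write $Q_*$ for the cube with center $x_0$ and side $\ell(Q)/J$.
\end{defn}

A half-space is accessible in every cube centered on its boundary, for any $\tau<\tau'<1$ and a suitable $J$. Uniform domains, and hence NTA and Lipschitz domains, are accessible with fixed data in all small cubes centered on the boundary. For unbounded uniform domains this holds at every scale.

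\subsection{Main results}

We say that \emph{boundary comparison holds with constant $H$} if all $u,v\in\cP(\Om,Q)$ satisfy
\begin{equation}\label{eq:BH}
 \esssup_{\Om\cap\tau Q}\frac uv\leq H\essinf_{\Om\cap\tau Q}\frac uv,
 \qquad
 \esssup_{\Om\cap\tau Q}u\leq H\fint_{Q_*}u\dx.
\end{equation}
These are the boundary Harnack inequality and the Carleson estimate. In the next three theorems we assume \eqref{eq:basic} and that $\Om$ is accessible in $Q$ with data $\mathbf g$. The constant $C$ depends only on $n$, $\mathbf g$ and the exponents.

The first theorem uses the coarse ratio of the cube $Q$ alone.

\begin{thm}\label{thm:coarse}
Let $(p,q,s,t)$ be admissible and suppose that $\Theta_a(Q)<\infty$.
\begin{enumerate}
\item If $\theta>1/2$, boundary comparison holds with
\[
 H=\exp\bigl(C\,\Theta_a(Q)^{1/(4\theta-2)}\bigr).
\]
\item If $\theta=1/2$, boundary comparison holds with a finite constant depending only on $a$, $Q$ and $\mathbf g$.
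\end{enumerate}
\end{thm}

The second is the boundary counterpart of the theorems of Trudinger and of Bella and Sch\"affner.

\begin{thm}\label{thm:moments}
Let $p,q\in(1,\infty]$, $|a|\in\mathrm L^p(Q)$ and $|a^{-1}|\in\mathrm L^q(Q)$, and suppose that
\begin{equation}\label{eq:range}
 0<\frac1p+\frac1q<\frac1{n-1}.
\end{equation}
Then boundary comparison holds with $H=\exp(C\,\mathcal K_a(Q)^{1/(4\theta-2)})$, where $\theta=1-\frac{n-1}2(\frac1p+\frac1q)$.
\end{thm}

The third concerns the uniform hypothesis of \cite{N}. It includes the uniformly elliptic case $\lambda\Id\leq a\leq K\lambda\Id$.

\begin{thm}\label{thm:uniform}
Let $(p,q,s,t)$ be any admissible tuple and suppose that $\Theta_a(Q')\leq K$ for all cubes $Q'\subset Q$. Then boundary comparison holds with $H=\exp(C\sqrt K\log(2K))$.
\end{thm}

All three results are optimal, already for scalar coefficients and a flat boundary.

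\begin{thm}\label{thm:sharp}
Let $Q=Q_{1/2}$ and $\Om=\{x_n>0\}$.
\begin{enumerate}
\item Let $p,q\in[1,\infty]$ and $1/p+1/q\geq1/(n-1)$. There are a coefficient $a=w\Id$, with $w\in\mathrm L^p(Q)$ and $w^{-1}\in\mathrm L^q(Q)$, and bounded $u,v\in\cP(\Om,Q)$ such that $u/v$ is essentially unbounded in every neighborhood of the origin.
\item For each admissible tuple with $\theta<1/2$, such $u,v$ exist for a scalar coefficient with $\Theta_a(Q)<\infty$.
\item Let $H(a)$ be the best constant in the first inequality of \eqref{eq:BH} for $\tau=7/8$, and let $a=w\Id$ range over uniformly elliptic scalar coefficients. For each admissible tuple with $\theta\geq1/2$ there is $c>0$ such that, for all large $K$,
\[
 \sup_{\Theta_a(Q)\leq K}H(a)\geq
 \begin{cases}\exp(cK^{1/(4\theta-2)}),&\theta>1/2,\\ \infty,&\theta=1/2.\end{cases}
\]
The first bound also holds for $\mathcal K_a(Q)$ in the setting of Theorem~\ref{thm:moments}.
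\item There is $c>0$ such that $\sup_{1\leq w\leq K}H(w\Id)\geq\exp(c\sqrt K\log K)$ for all large $K$.
\end{enumerate}
\end{thm}

\begin{rem}
For $1/(n-1)\leq1/p+1/q<2/(n-1)$, the interior Harnack inequality therefore holds and the boundary inequality fails. For uniformly elliptic equations, the exponent in the boundary constant exceeds that in the interior constant $\exp(C\sqrt K)$ of Bombieri and Giusti \cite{BG} by exactly one logarithm.
\end{rem}

Under \eqref{eq:range} solutions may be discontinuous even in the interior \cite[Proposition 6.1]{N}. Oscillation decay of quotients nevertheless holds on any range of scales on which concentric cubes are controlled.

\begin{cor}\label{cor:quotient}
Let $a$ satisfy \eqref{eq:basic} on every cube, fix an admissible tuple with $\theta>1/2$, and let $z\in\partial\Om$. Call $r$ regular if $\Theta_a(Q_r(z))\leq K$ and $\Om$ is accessible in $Q_r(z)$ with data $\mathbf g$.
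\begin{enumerate}
\item If every $r\in[\rho,R]$ is regular and $u,v\in\cP(\Om,Q_R(z))$, then
\[
 \essosc_{\Om\cap Q_{\tau\rho}(z)}\frac uv\leq C\Bigl(\frac\rho R\Bigr)^\beta\essinf_{\Om\cap Q_{\tau\rho}(z)}\frac uv,
\]
where $C$ and $\beta>0$ depend only on $n,K,\mathbf g$ and the tuple.
\item If there are arbitrarily large regular radii, then any two functions that belong to $\cP(\Om,Q_r(z))$ for all $r$ are proportional.
\end{enumerate}
\end{cor}

\begin{rem}
Let $a$ be stationary and ergodic, with $\mathbb E|a|^p+\mathbb E|a^{-1}|^q<\infty$ for finite exponents satisfying \eqref{eq:range}. Take $s,t$ so small that $\theta>1/2$. By \eqref{eq:momentproduct} and the ergodic theorem, $\limsup_{r\to\infty}\Theta_a(Q_r(z))$ is almost surely bounded by a deterministic constant. Thus, in unbounded uniform domains, boundary comparison holds at all large scales with a deterministic constant. Moreover, a positive solution vanishing on the whole boundary is unique up to a factor.
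\end{rem}

\subsection{Relation to the literature}

Boundary comparison for uniformly elliptic divergence form equations is due to Caffarelli, Fabes, Mortola and Salsa \cite{CFMS}. Harmonic functions in NTA and uniform domains were treated in \cite{JK,Ai}, and $A_2$ weights by Fabes, Jerison and Kenig \cite{FJK}. Barlow and Murugan \cite{BM} and Chen \cite{Ch} deduce the boundary inequality from a scale-invariant interior Harnack inequality, and Hara \cite{Ha} gives an abstract version based on growth lemmas. The closest earlier work is \cite{N}, which adapts the method of De Silva and Savin \cite{DSS} to uniform coarse ellipticity. All these results rest on estimates that are uniform on small balls. Under the hypotheses of Theorems~\ref{thm:coarse} and \ref{thm:moments}, the Harnack constant at scale $h$ can be exponential in a power of $1/h$. We know of no earlier boundary Harnack inequality under these hypotheses, nor of an earlier determination of the growth of the constant in Theorem~\ref{thm:uniform}.

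Our argument borrows from two sources. Balancing growth along chains against decay in thin sets is the principle behind Domar's theorem \cite{Do} and the box method of Bass and Burdzy \cite{BB1}. A threshold $1/2$ arising from such a balance appears in \cite{BB2}, for nondivergence operators in H\"older domains. The analytic tools come from the theory of coarse ellipticity, introduced in \cite{AK} and applied to regularity in \cite{AADKM,AAKT}. The selection of good surfaces is the mechanism of \cite{BS}. Testing with a piecewise affine extension from such a surface, corrected on each simplex, is an idea of \cite{AAKT}. Lemma~\ref{lem:poincare} is a variant of the multiscale Poincar\'e inequality of \cite{AKM}. We prove the versions that we need, and do not use the interior regularity theorems of these papers.

Thin conducting cylinders underlie the interior counterexamples of \cite{AAKT}. The additional ingredients in our examples are a roof that drains into the Dirichlet boundary and, at the critical exponent, a tapering of the cylinder.

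\subsection{Discussion of the proofs}

Put $\alpha=1-\theta$. For most radii $R$, the coarse contrast of all cubes of side $h$ near $\partial Q_R$ is at most of order $h^{-2\alpha}$. This has two consequences. First, Moser's logarithmic estimate along a John path gives $|\log u|+|\log v|\lesssim h^{-\alpha}$ on a fixed fraction of each such cube that is centered in $\Om$. Second, if a nonnegative subsolution vanishes on a fixed fraction of each such cube, its energy halves across a shell of width $h^{1-\alpha}$. A loss $\exp(h^{-\alpha})$ is thus met by a gain $\exp(-h^{\alpha-1})$, and the gain prevails when $\alpha<1/2$. We apply this to $(u-mv)_+$, increasing $m$ slightly as $h$ decreases. The iteration involves only energies and measures of level sets, so it needs no pointwise estimate on the exceptional cubes.

The examples realize both bounds at once. A half-tube of radius $\delta$ and contrast $K$ lies along the boundary. A solution fed through its end loses a factor $\exp(-C/(\delta\sqrt K))$, whereas a solution entering through its roof loses $\exp(-c\sqrt K)$. The two cease to be comparable when $K\delta$ is large.

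\subsection{Organization of the paper}

Section~\ref{sec:local} introduces the local contrast. Section~\ref{sec:decay} proves the chain and decay estimates. Section~\ref{sec:comparison} combines them into a criterion for boundary comparison and derives the positive results. Section~\ref{sec:examples} proves Theorem~\ref{thm:sharp}.

\section{Energy calculus and the local contrast}\label{sec:local}

After translation and dilation we assume that $Q=Q_{1/2}$. Put $h_k=3^{-k}$, let $\cD_k$ be the family of closed triadic subcubes of side $h_k$, and let $\cD_k^*$ consist of those $P\in\cD_k$ with $9P\subset Q$. The triangulation $\cT_k$ is cut out by the hyperplanes $x_i\in\frac12+h_k\Z$ and $x_i-x_j\in h_k\Z$. Hence $\cT_{k+1}$ refines $\cT_k$, and values at the vertices of $\cT_k$ determine a continuous piecewise affine function. We write $(f)_U=\fint_Uf\dx$.

\subsection{Truncation and testing}

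We use the following standard consequences of the chain rule and dominated convergence, see \cite[Subsection 2.2]{N}. Let $U\Subset Q$ be open. Composition with a Lipschitz, piecewise $C^1$ function $S$ preserves $\cV(Q)$. If $S(0)=0$, it also preserves $\cV(\Om,Q)$ and $\cV_0(U)$. Bounded or nonnegative elements of these spaces have uniformly bounded or nonnegative smooth approximants, respectively. Multiplying the approximants shows that the product of bounded elements of $\cV(\Om,Q)$ and $\cV_0(U)$ lies in $\cV_0(\Om\cap U)$. Finally, Lipschitz functions vanishing outside $U$ belong to $\cV_0(U)$.

The first lemma lets us work across $\partial\Om$, as in \cite[Lemma 4.1]{N}.

\begin{lem}\label{lem:sub}
Let $u,v\in\cP(\Om,Q)$, $w\in\{v,1\}$ and $m\geq0$. Then $f=(u-mw)_+$ is a subsolution in $Q$.
\end{lem}

\begin{proof}
In both cases $f\in\cV(\Om,Q)$. For $0\leq\varphi\in C_0^\infty(Q)$ we may therefore test the equation for $u-mw$ with $\varphi\min\{f/\eps,1\}$. Discarding a nonnegative term gives $\int\min\{f/\eps,1\}\,a\nabla f\cdot\nabla\varphi\dx\leq0$. Let $\eps\downarrow0$.
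\end{proof}

The upper coarse matrices enter only through the next construction.

\begin{lem}\label{lem:replace}
Let $F\geq0$ be Lipschitz and vanish outside an open cube $U\Subset Q$. Suppose that $F$ is affine on each member of a countable family of disjoint simplices $T\subset U$. There is $\widetilde F\in\cV_0(U)$, equal to $F$ off these simplices, such that $0\leq\widetilde F\leq\max F$ and $\cE_T(\widetilde F)\leq|T|\,|a_T|\,\bigl|\nabla F|_T\bigr|^2$ for each $T$.
\end{lem}

\begin{proof}
Let $F+\chi_T$, with $\chi_T\in\cV_0(T)$, minimize the energy on $T$. By \eqref{eq:upper} it satisfies the stated energy bound. Orthogonality gives $\cE_T(\chi_T)\leq\cE_T(F)$, so $\sum_T\chi_T$ converges in $\cV_0(U)$ by \eqref{eq:basic}. Truncate $F+\sum_T\chi_T$ to the interval $[0,\max F]$.
\end{proof}

\subsection{Poincar\'e and logarithmic estimates}

For $P\in\cD_k^*$ define
\[
 A(P)=\max_{T\in\cT_{k+1},\,T\subset5P}|a_T|^{1/2},\qquad
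 B(P)=\sum_{i\geq0}(i+1)3^{-i}\Bigl(\mean_{T\in\cT_{k+i},\,T\subset3P}|a_{*,T}^{-1}|\Bigr)^{1/2}.
\]
The product $A(P)B(P)$ plays the role of the square root of the ellipticity ratio near $P$. We assume that every $B(P)$ is finite. This holds under the hypotheses of Theorems~\ref{thm:coarse}--\ref{thm:uniform}, because $\sup_kY_k<\infty$ and $t<1$.

The quantity $B(P)$ is a Poincar\'e constant.

\begin{lem}\label{lem:poincare}
For $P\in\cD_k^*$ and $f\in\cV(Q)$,
\[
 \fint_{3P}|f-(f)_{3P}|\dx\leq C_nh_kB(P)\bigl(|P|^{-1}\cE_{3P}(f)\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
We may take $f$ smooth. Let $\Pi_j$ denote averaging over the cubes of $\cD_j$, and let $\|\cdot\|$ be the norm of $\mathrm L^1(3P)$. For $j\geq k$ and neighbors $S$, $S'=S+h_je_i$ in $\cD_j$,
\[
 (f)_{S'}-(f)_S=h_j^{1-n}\int_{S\cup S'}\zeta\,\partial_if\dx,
\]
where $\zeta$ is the tent function of $x_i$ that equals one on the common face. Expand $\zeta=\Pi_j\zeta+\sum_{l>j}(\Pi_l-\Pi_{l-1})\zeta$. The term of index $l\geq j$ is constant on the cubes of $\cD_l$ and bounded by $Ch_l/h_j$. Summing over neighbors in $3P$, we get
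\[
 h_j^n\sum_{S,S'}|(f)_{S'}-(f)_S|\leq C\sum_{l\geq j}h_l\|\Pi_l\nabla f\|.
\]
The left side controls $\|\Pi_jf-\Pi_{j-1}f\|$ if $j>k$, and $\|\Pi_kf-(f)_{3P}\|$ if $j=k$. Hence
\[
 \|f-(f)_{3P}\|\leq C\sum_{l\geq k}(l-k+1)h_l\|\Pi_l\nabla f\|.
\]
Optimizing over $e$ in \eqref{eq:lower} gives $|(\nabla f)_T|^2\leq|a_{*,T}^{-1}|\,|T|^{-1}\cE_T(f)$. The Cauchy--Schwarz inequality over $T\in\cT_l$ finishes the proof.
\end{proof}

Together, the last two lemmas give a local form of Moser's logarithmic estimate.

\begin{lem}\label{lem:log}
If $u\in\cP(\Om,Q)$, $P\in\cD_k^*$ and $5P\subset D$, then $\log u\in\mathrm L^1(3P)$ and
\[
 \fint_{3P}|\log u-(\log u)_{3P}|\dx\leq C_nA(P)B(P).
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:replace} to a cutoff that is piecewise affine on $\cT_{k+1}$, using the simplices in $5P\setminus3P$. We obtain $\varphi$, supported in $5P$, with $0\leq\varphi\leq1$, $\varphi=1$ on $3P$ and $\cE_Q(\varphi)\leq CA(P)^2h_k^{n-2}$. Testing with $\varphi^2/(u+\eps)$ gives $\cE_{3P}(\log(u+\eps))\leq4\cE_Q(\varphi)$. By Lemma~\ref{lem:poincare},
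\[
 \fint_{3P}\fint_{3P}|\log(u(x)+\eps)-\log(u(y)+\eps)|\dx\,\mathrm dy\leq CA(P)B(P).
\]
Let $\eps\downarrow0$ and use Fatou's lemma.
\end{proof}

\section{Chains and energy decay}\label{sec:decay}

In this section and in Subsection~\ref{sec:criterion}, $\Om$ is accessible in $Q$ and constants depend only on $n$ and $\mathbf g$. Let $r_0<r_1<r_2<r_3$ be equally spaced, with $r_0=\tau/2$ and $r_3=\tau'/2$. For $R\in(r_0,r_3)$ define
\begin{align*}
 g_j(R)&=1+\max\bigl\{A(P)B(P):P\in\cD_j^*,\ \dist(P,\partial Q_R)\leq210J^2h_j\bigr\},\\
 G_k(R)&=\sum_{j\geq0}\min\{1,3^{k-j}\}\,g_j(R),
\end{align*}
with $\max\emptyset=0$. The coarse scales in $G_k$ govern growth along chains, and the fine scales govern decay. We consider only indices $k$ with
\begin{equation}\label{eq:klarge}
 100h_k\leq\min\{r_0,\ r_1-r_0,\ 1/2-r_3\}.
\end{equation}
Let $\cD_j(R)$ be the family of $P\in\cD_j$ with $\dist(P,\partial Q_R)\leq2h_j$. For $j\geq k$ these cubes belong to $\cD_j^*$, and their triples lie within distance $4h_j$ of $\partial Q_R$.

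\subsection{The chain estimate}

Fix a triadic cube $P_*\ni x_0$ with side in $(1/(30J),1/(10J)]$. Then $9P_*\subset D$ and $3P_*\subset Q_*$. Let $u,v\in\cP(\Om,Q)$ be normalized by
\begin{equation}\label{eq:normalize}
 (\log u)_{3P_*}=(\log v)_{3P_*}=0.
\end{equation}

The next lemma shows that, near a good surface, both solutions are controlled on a definite part of every small cube.

\begin{lem}\label{lem:chain}
There are $C_1\geq1$ and $c_0>0$ such that the set
\[
 \Gamma(L)=(Q\setminus D)\cup\{x\in D:|\log u|+|\log v|\leq C_1L\}
\]
satisfies $|\Gamma(L)\cap3P|\geq2c_0h_k^n$ whenever $r_0<R<r_3-4h_k$, $G_k(R)\leq L$ and $P\in\cD_k(R)$.
\end{lem}

\begin{proof}
If $P\cap D=\emptyset$, then $P\subset\Gamma(L)$. Otherwise take $x\in P\cap D\subset\tau'Q$ and its path $\gamma$ from Definition~\ref{def:access}. Put $\sigma_0=h_k/(2J)$ and $\sigma_{i+1}=\min\{1,(1+\frac1{60J^2})\sigma_i\}$, stopping at the value one. Choose triadic cubes $P_i\ni\gamma(\sigma_i)$ with sides in $(\sigma_i/(30J),\sigma_i/(10J)]$, the last of them being $P_*$.

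Then $9P_i\subset D$ and $3P_0\subset3P$. Both $3P_i$ and $3P_{i+1}$ contain $Q_{\sigma_i/(60J)}(\gamma(\sigma_i))$. Moreover,
\[
 \dist(P_i,\partial Q_R)\leq J\sigma_i+3h_k\leq7J\sigma_i\leq210J^2\ell(P_i).
\]
Each generation occurs a bounded number of times in the chain, and $\ell(P_i)>h_k/(60J^2)$. Hence $\sum_iA(P_i)B(P_i)\leq CG_k(R)$. Comparing consecutive means by Lemma~\ref{lem:log} and using \eqref{eq:normalize}, we obtain
\[
 \fint_{3P_0}\bigl(|\log u|+|\log v|\bigr)\dx\leq CL.
\]
With $C_1=2C$, at least half of $3P_0$ lies in $\Gamma(L)$.
\end{proof}

\subsection{The flux through a good surface}

For $f\in\cV(Q)$ write
\[
 e_f(R)=\cE_{Q_R}(f),\qquad e_f^*(R)=\sup_{0<\eta\leq4h_k}\frac{e_f(R+\eta)-e_f(R-\eta)}\eta.
\]
The following lemma bounds the energy inside a surface by the energy density near it.

\begin{lem}\label{lem:flux}
Let $f\geq0$ be a subsolution in $Q$. For almost every $R\in(r_0,r_3-4h_k)$ such that $G_k(R)<\infty$ and
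\begin{equation}\label{eq:porous}
 |\{f=0\}\cap3P|\geq c_0h_k^n\qquad\text{for all }P\in\cD_k(R),
\end{equation}
we have $e_f(R)\leq Ch_kG_k(R)\,e_f^*(R)$.
\end{lem}

\begin{proof}
Choose smooth $\varphi_i\geq0$ converging to $f$ on $Q_{r_3}$ in $\mathrm L^1$ and in energy. By the weak type inequality for the one-dimensional maximal function, we may pass to a subsequence for which $e^*_{\varphi_i-f}(R)\to0$ and $e_f^*(R)<\infty$ for almost every $R$. Fix such a radius, and let $\varphi$ be one of the $\varphi_i$.

We first extend $\varphi|_{Q_R}$. For $j\geq k$, let $R_j$ be the least element of $\frac12+h_j\Z$ with $R_j\geq R+h_j$. Then $Q_{R_j}$ is tiled by cubes of $\cD_j$, and $R_{j+1}<R_j<R+2h_j$. The shells $S_j=Q_{R_j}\setminus Q_{R_{j+1}}$ fill $Q_{R_k}\setminus\overline{Q_R}$, and $S_j$ is tiled by simplices of $\cT_{j+1}$. Let $I_j\varphi$ be piecewise affine on $\cT_j$, with value $(\varphi)_{Q_{h_j}(z)}$ at each vertex $z$.

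Define $F=\varphi$ on $\overline{Q_R}$ and $F=0$ outside $Q_{R_k}$. On $S_j$ let $F$ be piecewise affine on $\cT_{j+1}$. At vertices on $\partial Q_{R_j}$ give it the values of $I_j\varphi$ if $j>k$, and the value zero if $j=k$. At the other vertices give it the values of $I_{j+1}\varphi$. Since the triangulations are nested, the two definitions on $\partial Q_{R_{j+1}}$ both equal $I_{j+1}\varphi$.

Let $T\in\cT_{j+1}$ lie in $S_j$, and let $P\in\cD_j$ contain $T$. Then $P\in\cD_j(R)$. Apart from the zeros on $\partial Q_{R_k}$, the value of $F$ at each vertex of $T$ is a convex combination of means of $\varphi$ over subcubes of $3P$ of comparable size. Thus, on $T$,
\begin{equation}\label{eq:gradF}
 |\nabla F|\leq\frac C{h_j}\fint_{3P}|\varphi-(\varphi)_{3P}|\dx\quad(j>k),
 \qquad
 |\nabla F|\leq\frac C{h_k}(\varphi)_{3P}\quad(j=k).
\end{equation}
Also $|F-\varphi|\leq C_\varphi h_j$ on $S_j$ for $j>k$. Hence $F$ is Lipschitz and nonnegative.

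Apply Lemma~\ref{lem:replace} to the simplices in the shells, and test the subsolution inequality with $\widetilde F$. This gives
\[
 \cE_{Q_R}(f,\varphi)\leq\sum_{j\geq k}\Sigma_j,\qquad
 \Sigma_j=\sum_{T\in\cT_{j+1},\,T\subset S_j}\cE_T(f)^{1/2}\bigl(|T|\,|a_T|\bigr)^{1/2}\bigl|\nabla F|_T\bigr|.
\]
For $j>k$ we use \eqref{eq:gradF}, Lemma~\ref{lem:poincare} and the bounded overlap of the cubes $3P$ to get
\[
 \Sigma_j\leq C\sum_{P\in\cD_j(R)}A(P)B(P)\,\cE_{3P}(f)^{1/2}\cE_{3P}(\varphi)^{1/2}
 \leq Ch_jg_j(R)\bigl(e_f^*(R)\,e_\varphi^*(R)\bigr)^{1/2}.
\]
For $j=k$ we have the finite sum
\[
 \Sigma_k\leq C\sum_{P\in\cD_k(R)}A(P)\,\cE_{3P}(f)^{1/2}|P|^{1/2}h_k^{-1}(\varphi)_{3P}.
\]

Now take $\varphi=\varphi_i$ and let $i\to\infty$. Then $(\varphi_i)_{3P}\to(f)_{3P}$, and \eqref{eq:porous} gives $(f)_{3P}\leq C\fint_{3P}|f-(f)_{3P}|\dx$. Lemma~\ref{lem:poincare} therefore yields $\limsup_i\Sigma_k\leq Ch_kg_k(R)e_f^*(R)$. Since $(e^*_\varphi(R))^{1/2}$ is a seminorm in $\varphi$, we also have $e^*_{\varphi_i}(R)\to e_f^*(R)$. Finally $\cE_{Q_R}(f,\varphi_i)\to e_f(R)$ and $\sum_{j\geq k}h_jg_j\leq h_kG_k$.
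\end{proof}

Iteration over many thin shells turns this bound into exponential decay. A quarter of the radii may be uncontrolled.

\begin{lem}\label{lem:decay}
There is $c_1>0$ with the following property. Let $L\geq1$, and let $I=(R_-,R_+)\subset(r_0,r_3)$ satisfy $|I\cap\{G_k>L\}|\leq|I|/4$. If $f\geq0$ is a subsolution in $Q$ and
\begin{equation}\label{eq:smallset}
 |\{f>0\}\cap\Gamma(L)\cap Q_{R_+}|\leq c_0h_k^n,
\end{equation}
then
\[
 e_f(R_-)\leq2\exp\Bigl(-\frac{c_1|I|}{h_kL}\Bigr)e_f(R_+).
\]
\end{lem}

\begin{proof}
Let $C_2\geq64$ and $m=\lfloor|I|/(C_2h_kL)\rfloor$. It suffices to prove $e_f(R_-)\leq2^{-m/2}e_f(R_+)$, so assume $m\geq1$. Divide $I$ into $m$ equal intervals. At least $m/2$ of them have $G_k\leq L$ on at least half of their length. Let $I'=(b,b')$ be one of these.

The radii in $I'$ with $G_k\leq L$ and at distance more than $4h_k$ from the endpoints form a set of measure at least $|I'|/4$. They satisfy \eqref{eq:porous}, by Lemma~\ref{lem:chain} and \eqref{eq:smallset}. Apply the weak type inequality to the measure $\mathrm de_f$ restricted to $I'$. It shows that $e_f^*(R)\leq Ce_f(b')/|I'|$ on a subset of positive measure of these radii. Lemma~\ref{lem:flux} then gives
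\[
 e_f(b)\leq Ch_kL|I'|^{-1}e_f(b')\leq\tfrac12e_f(b'),
\]
if $C_2$ is large. On the remaining intervals we use that $e_f$ is nondecreasing.
\end{proof}

\section{The Carleson estimate and boundary Harnack}\label{sec:comparison}

\subsection{A criterion for boundary comparison}\label{sec:criterion}

All the positive results follow from the next proposition.

\begin{prop}\label{prop:criterion}
There are $\eps_0\in(0,1)$ and $C$, depending only on $n$ and $\mathbf g$, with the following property. Let $k_0\geq1$, and suppose that numbers $L_k$ satisfy, for all $k\geq k_0$,
\begin{gather}
 k\leq L_k\leq L_{k+1}\leq\tfrac95L_k,\qquad
 A(P),B(P)\leq e^{L_k}\quad\text{for }P\in\cD_k^*,\label{eq:H1}\\
 |\{R\in(r_0,r_3):G_k(R)>L_k\}|\leq h_kL_k^2,\qquad
 \sum_{j\geq k_0}h_jL_j^2\leq\eps_0.\label{eq:H2}
\end{gather}
Then boundary comparison holds with $H=\exp(CL_{k_0})$.
\end{prop}

\begin{proof}
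Normalize $u,v$ by \eqref{eq:normalize}, and put $\Gamma_k=\Gamma(L_k)$ and $\rho_k=Nh_kL_k^2$. The constant $N\geq4$ is fixed below, and $C,C_3,\dots,C_6$ do not depend on it. Afterwards we take $\eps_0$ so small that $4N\eps_0\leq r_1-r_0$ and that $h_{k_0}\leq\eps_0$ implies \eqref{eq:klarge}. Since $L_k\geq k\geq1$, constants and powers of $h_k^{-1}$ are bounded by $e^{CL_k}$. By \eqref{eq:H2}, Lemma~\ref{lem:decay} applies with $L=L_k$ on every interval of length $\rho_k$ in $(r_0,r_3)$, and its decay factor is $2e^{-c_1NL_k}$.

\emph{Step 1: an energy bound.} Let $R_{k_0}=r_2$, $R_{k+1}=R_k+\rho_k$ and $E_k=e_u(R_k)$. All these radii are less than $r_3$. Put $m=e^{C_1L_k}$. The subsolution $(u-m)_+$ vanishes on $\Gamma_k$, so
\[
 e_{(u-m)_+}(R_k)\leq2e^{-c_1NL_k}E_{k+1}.
\]
Since $\rho_k\geq4h_k$, Lemma~\ref{lem:replace} on $\cT_{k+1}$ and \eqref{eq:H1} give $\varphi\in\cV_0(Q_{R_{k+1}})$ with $0\leq\varphi\leq1$, $\varphi=1$ on $Q_{R_k}$ and $\cE_Q(\varphi)\leq Ch_k^{-2}e^{2L_k}$. Testing the equation with $\varphi\min\{u,m\}$ gives
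\[
 e_{\min\{u,m\}}(R_k)\leq m\,\cE_Q(\varphi)^{1/2}E_{k+1}^{1/2}.
\]
Adding the two estimates, we find
\[
 E_k\leq2e^{-c_1NL_k}E_{k+1}+e^{C_3L_k}E_{k+1}^{1/2}.
\]
Let $C_4=10(C_3+1)$ and require $c_1N\geq2C_4$. If $E_{k+1}\leq e^{C_4L_{k+1}}$, then $L_{k+1}\leq\frac95L_k$ gives
\[
 E_k\leq2+e^{(C_4-1)L_k}\leq e^{C_4L_k}.
\]
The last bound holds for all large $k$, because $E_k\leq e_u(r_3)<\infty$. By downward induction it holds for $k=k_0$. The same argument applies to $v$, and so
\begin{equation}\label{eq:energybound}
 e_u(r_2),\ e_v(r_2)\leq e^{C_4L_{k_0}}.
\end{equation}

\emph{Step 2: truncations.} Let $w\in\{v,1\}$ and define
\[
 m_{k_0}=e^{C_1L_{k_0}},\qquad m_{k+1}=m_k+2^{-k},\qquad f_k=(u-m_kw)_+.
\]
The $f_k$ are subsolutions in $Q$ and vanish on $\Gamma_{k_0}$. By \eqref{eq:energybound},
\begin{equation}\label{eq:fkenergy}
 e_{f_k}(r_2)\leq e^{C_5L_{k_0}}.
\end{equation}
We now let the radii decrease. Put $R_{k_0}=r_2$, $R_k'=R_k-\rho_k$ and $R_{k+1}=R_k-2\rho_k$. All these radii exceed $r_1$. We claim that
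\begin{equation}\label{eq:L1}
 \int_{Q_{R_k'}}f_k\dx\leq e^{C_6L_k}e_{f_k}(R_k)^{1/2}.
\end{equation}
The cubes $P\in\cD_k$ that meet $Q_{R_k'}$ satisfy $3P\subset Q_{R_k}$. They form a connected family with at most $h_k^{-n}$ members. Comparing means on overlapping triples, by Lemma~\ref{lem:poincare} and \eqref{eq:H1}, we find a number $b$ with
\[
 \int_{Q_{R_k'}}|f_k-b|\dx\leq Ch_k^{-2n}e^{L_k}e_{f_k}(R_k)^{1/2}.
\]
By \eqref{eq:H2} there is $R\in(r_0,(r_0+r_1)/2)$ with $G_{k_0}(R)\leq L_{k_0}$. Lemma~\ref{lem:chain} then gives $|\Gamma_{k_0}\cap Q_{r_1}|\geq c_0h_k^n$. As $f_k$ vanishes on this set, $c_0h_k^n|b|$ is at most the last integral. This proves \eqref{eq:L1}.

\emph{Step 3: iteration.} We show by induction that
\begin{equation}\label{eq:induction}
 |\{f_{k+1}>0\}\cap\Gamma_k\cap Q_{R_k'}|\leq c_0h_k^n,\qquad k\geq k_0.
\end{equation}
For $k=k_0$ the set is null. Assume \eqref{eq:induction} for some $k$. Lemma~\ref{lem:decay} on $(R_{k+1},R_k')$ and \eqref{eq:fkenergy} give $e_{f_{k+1}}(R_{k+1})\leq2e^{(C_5-c_1N)L_k}$. By \eqref{eq:L1},
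\begin{equation}\label{eq:L1small}
 \int_{Q_{R_{k+1}'}}f_{k+1}\dx\leq e^{(C-c_1N/2)L_k}.
\end{equation}
Almost every point of $\{f_{k+2}>0\}\cap\Gamma_{k+1}$ lies in $D$, and there
\[
 f_{k+1}\geq2^{-k-1}w\geq2^{-k-1}e^{-C_1L_{k+1}}.
\]
By Chebyshev's inequality, the part of this set in $Q_{R'_{k+1}}$ has measure at most $e^{(C-c_1N/2)L_k}$, with a larger $C$. If $N$ is large, depending only on $n$ and $\mathbf g$, this is at most $c_0h_{k+1}^n$. We fix such an $N$, and the induction is complete.

Letting $k\to\infty$ in \eqref{eq:L1small} gives $u\leq(m_{k_0}+1)w$ almost everywhere in $Q_{r_0}=\tau Q$. Taking $w=v$, and then exchanging $u$ and $v$, proves the first inequality in \eqref{eq:BH}. Taking $w=1$ proves the second, since \eqref{eq:normalize} and Jensen's inequality give $1\leq(u)_{3P_*}\leq C(u)_{Q_*}$.
\end{proof}

\subsection{Moments of the local contrast}

From now on constants may also depend on the exponents. Multiplying $a$ by a positive number changes neither the solutions nor the ratios, so we assume that $\sup_kY_k=1$. Put
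\[
 X=1+\sup_kX_k,\qquad\frac1\kappa=\frac1{2p}+\frac1{2q},\qquad\alpha=1-\theta=s+t+\frac{n-1}\kappa.
\]
Then $X^2\leq C\Theta_a(Q)$ for admissible tuples. When $s=t=0$, \eqref{eq:averages} gives $X^2\leq4\mathcal K_a(Q)$. In all three theorems, $2<\kappa<\infty$ and $\alpha>0$.

The dimension $n-1$ enters in the next lemma, because a cube of side $h$ is near $\partial Q_R$ only for a set of radii of measure $Ch$.

\begin{lem}\label{lem:moments}
For $k\geq0$ and $P\in\cD_k^*$,
\[
 \|g_k\|_{\mathrm L^\kappa(r_0,r_3)}\leq1+CX_{k+1}h_k^{-\alpha},\qquad A(P)+B(P)\leq CXh_k^{-n}.
\]
\end{lem}

\begin{proof}
For a function $F$ on $\cD_k^*$ write $[F]_m=(h_k^n\sum_PF(P)^m)^{1/m}$. Bounded overlap gives $[A]_{2p}\leq CX_{k+1}h_k^{-s}$. The inequalities of Minkowski and Jensen give
\[
 [B]_{2q}\leq C\sum_{i\geq0}(i+1)3^{-i}h_{k+i}^{-t}Y_{k+i}\leq Ch_k^{-t}.
\]
These two bounds imply the pointwise estimate. By H\"older's inequality, $[AB]_\kappa\leq CX_{k+1}h_k^{-s-t}$. It remains to note that
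\[
 \int_{r_0}^{r_3}(g_k-1)^\kappa\,\mathrm dR\leq Ch_k\sum_P\bigl(A(P)B(P)\bigr)^\kappa=Ch_k^{1-n}[AB]_\kappa^\kappa.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:coarse} and \ref{thm:moments}}

If $\theta>1/2$, so that $0<\alpha<1/2$, put $\gamma_k=C'Xh_k^{-\alpha}$. If $\theta=1/2$, put
\[
 b_k=\sum_{j\geq0}3^{-|j-k|/100}\bigl(X_{j+1}+h_j^{1/2}\bigr),\qquad\gamma_k=C'Xb_kh_k^{-1/2}.
\]
In the second case $\sum_kb_k<\infty$ and $b_k\geq3^{-k/100}$. In both cases, Lemma~\ref{lem:moments} and Minkowski's inequality show that, for large $C'$,
\[
 \|G_k\|_{\mathrm L^\kappa(r_0,r_3)}\leq\gamma_k,\qquad
 k\leq\gamma_k\leq\gamma_{k+1}\leq3^{0.51}\gamma_k,\qquad
 A(P),B(P)\leq e^{\gamma_k}
\]
for $P\in\cD_k^*$. Define $L_k=(\gamma_k^\kappa/h_k)^{1/(\kappa+2)}$. Then
\[
 h_kL_k^2=(\gamma_k/L_k)^\kappa=(h_k\gamma_k^2)^{\kappa/(\kappa+2)},\qquad
 1\leq L_{k+1}/L_k\leq3^{0.51}<9/5.
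\]
Chebyshev's inequality gives the first condition in \eqref{eq:H2}. Suppose that $k_0\geq1$ satisfies
\begin{equation}\label{eq:k0}
 \sum_{k\geq k_0}(h_k\gamma_k^2)^{\kappa/(\kappa+2)}\leq\eps_0.
\end{equation}
Then $\gamma_k\leq L_k\leq3^{k/2}$ for $k\geq k_0$. All hypotheses of Proposition~\ref{prop:criterion} hold, and boundary comparison follows with $H=\exp(C3^{k_0/2})$.

If $\theta>1/2$, then $h_k\gamma_k^2=(C'X)^2h_k^{2\theta-1}$. The series in \eqref{eq:k0} is geometric, and we can take $3^{k_0}\leq CX^{2/(2\theta-1)}$. This proves Theorem~\ref{thm:coarse}(i) and Theorem~\ref{thm:moments}. If $\theta=1/2$, then $h_k\gamma_k^2=(C'Xb_k)^2$. The series converges because $2\kappa/(\kappa+2)\geq1$, so \eqref{eq:k0} holds for some $k_0$. This proves Theorem~\ref{thm:coarse}(ii).\qed

\subsection{Proof of Theorem~\ref{thm:uniform}}

For $P\in\cD_k^*$, the triangulation $\cT_{i+2}(9P)$ consists of the simplices of $\cT_{k+i}$ in $9P$. Since $t<1$, the definitions give $A(P)B(P)\leq C\Theta_a(9P)^{1/2}\leq C\sqrt K$. Hence $G_k\leq Ck\sqrt K$ everywhere for $k\geq1$. Take $L_k=C'k\sqrt K$ for $k\geq2$, with $C'$ large. Then \eqref{eq:H1} follows from Lemma~\ref{lem:moments}, and the sets in \eqref{eq:H2} are empty. The sum in \eqref{eq:H2} is at most $CK2^{-k_0}$, which is below $\eps_0$ for some $k_0\leq C\log(2K)$. Proposition~\ref{prop:criterion} gives the result.\qed

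\subsection{Proof of Corollary~\ref{cor:quotient}}

Let $H\geq2$ be a constant for which Theorem~\ref{thm:coarse}(i) holds at all regular radii. Suppose that $r$ is regular and that $u/v$ has finite essential infimum $m$ and supremum $m'$ in $\Om\cap Q_r(z)$. Compare $u-mv+\eps v$ and $m'v-u+\eps v$ with $v$, let $\eps\downarrow0$, and add the two inequalities. The oscillation of $u/v$ in $\Om\cap Q_{\tau r}(z)$ is then at most $\frac{H-1}{H+1}(m'-m)$. Assertion (i) follows by applying \eqref{eq:BH} at radius $R$ and iterating this contraction.

In (ii), letting $r\to\infty$ through regular radii gives $\esssup_\Om u/v\leq H\essinf_\Om u/v$. Apply this to $u-mv+\eps v$, with $m=\essinf_\Om u/v$, and let $\eps\downarrow0$.\qed

\section{Sharpness of the ranges and constants}\label{sec:examples}

In this section $d=n-1\geq2$ and $x=(x_1,y)$ with $y\in\R^d$, so that $y_d=x_n$. We use Euclidean polar coordinates $y=r\omega$. Let $Q^+=Q\cap\{x_n>0\}$.

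Our coefficients equal $\Id$ for $x_n>1/4$ and are uniformly elliptic on compact subsets of $Q^+$. We always take for $u$ and $v$ the energy minimizers in
\[
 x_n+\cV_0(Q^+)\qquad\text{and}\qquad(x_n-1/4)_++\cV_0(Q^+),
\]
extended by zero. They take values in $[0,1/2]$, are continuous and positive in $Q^+$, and belong to $\cP(\{x_n>0\},Q)$. The maximum principle in $\{x_n>1/4\}$ gives $v\geq x_n-1/4$. Hence
\begin{equation}\label{eq:reference}
 u/v\leq4\quad\text{at the point }\tfrac38e_n\in\tfrac78Q.
\end{equation}

\subsection{Traps and reduction to scalar coefficients}

For a smooth function $\sigma\colon[-\frac12,\frac12]\to(0,\frac18]$, consider the half-tube
\[
 U=\{|x_1|<1/2,\ r<\sigma(x_1),\ y_d>0\}.
\]
Its \emph{roof} is the part of $\partial U$ where $r=\sigma(x_1)$, and its \emph{width} is $\max\sigma$.

\begin{defn}
A uniformly elliptic coefficient on $U$ is a \emph{trap of strength $Z$} if there are a subsolution $\underline u\geq0$ and a supersolution $\overline v\geq0$ in $H^1(U)\cap C(U)$ such that
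\[
 \underline u\leq x_n\ \text{ on }\partial U,\qquad
 \underline u=0\ \text{ and }\ \overline v\geq1\ \text{ on the roof},
\]
and $\underline u(x_*)>Z\overline v(x_*)$ at some point $x_*\in U\cap\{x_1=0\}$.
\end{defn}

Suppose that $a$ agrees in $U$ with a trap. On $\partial U$ minus the roof we have $u=x_n$ and $v=0$. The comparison principle in $U$ gives $u\geq\underline u$ and $v\leq\overline v$. Therefore
\begin{equation}\label{eq:trapped}
 u(x_*)/v(x_*)>Z,
\end{equation}
regardless of the values of $a$ outside $U$.

Homogenization allows us to construct traps from matrices.

\begin{lem}\label{lem:scalar}
Let $a$ be a trap of strength $Z$ with $\lambda(x_1)\Id\leq a\leq\Lambda(x_1)\Id$, where $\lambda,\Lambda$ are positive and continuous on $[-\frac12,\frac12]$. There is a scalar trap $w\Id$ of strength $Z$ on the same half-tube with $c_n\lambda\leq w\leq C_n\Lambda$.
\end{lem}

\begin{proof}
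We use the theorem of Marino and Spagnolo \cite{MS}: a symmetric measurable field with constant bounds $\lambda_0\Id\leq a\leq\Lambda_0\Id$ is a $G$-limit of scalar fields with values in $[c_n\lambda_0,C_n\Lambda_0]$. (This also follows from the two-phase $G$-closure theorem \cite[Chapter 2]{Al}, with phases $\lambda_0/(n+1)$ and $3\Lambda_0$ in equal proportions.) Apply it on finitely many slices of $U$ on which $\lambda$ and $\Lambda$ vary by a factor of at most two. By locality of $G$-convergence, we obtain scalar fields $w_i$ with the required bounds that $G$-converge to $a$ in $U$.

Let $u_i,v_i\geq0$ be the solutions for $w_i\Id$ with boundary values $\underline u,\overline v$. They converge to the corresponding solutions for $a$, weakly in $H^1(U)$ and, by the De Giorgi--Nash estimate, locally uniformly. The limits lie above $\underline u$ and below $\overline v$, respectively. Thus $u_i(x_*)>Zv_i(x_*)$ for large $i$.
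\end{proof}

Let $\nu^2$ be the first Dirichlet eigenvalue of the half-ball $\{z\in\R^d:|z|<1,\ z_d>0\}$, so that $\nu\geq\pi$. Its positive eigenfunction $\phi$ is $z_d$ times a smooth radial function. We normalize it so that $\phi\leq z_d$, and extend it by zero to $|z|\geq1$.

\subsection{Straight traps}

The next lemma quantifies the competition between the tube and its roof.

\begin{lem}\label{lem:straight}
Let $0<2\delta\leq\sigma\leq1/8$, $\lambda>0$ and $K\geq4d^2$ be constants. There is a trap of width $\sigma$, with $\lambda\Id\leq a\leq K\lambda\Id$, of strength
\[
 c_n\delta\exp\Bigl(\frac{\sqrt K}4\log\frac\sigma\delta-\frac\nu{\delta\sqrt K}\Bigr).
\]
\end{lem}

\begin{proof}
Let $\widetilde K=1$ for $r<\delta$ and $\widetilde K=K$ for $r>\delta$. Define $a$ by
\[
 a\nabla f\cdot\nabla f=\lambda\bigl(K(\partial_1f)^2+(\partial_rf)^2+\widetilde Kr^{-2}|\nabla_\omega f|^2\bigr).
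\]
With $\mu=\nu/(\delta\sqrt K)$, put $\underline u=\delta e^{-\mu(x_1+1/2)}\phi(y/\delta)$. This is a nonnegative solution for $r<\delta$, continued by zero. It is therefore a subsolution, and $\underline u\leq x_n$.

On the upper hemisphere, the function $F=(1+\omega_d)^{1/2}$ satisfies $1\leq F\leq\sqrt2$ and
\[
 -\Delta_\omega F=\frac{1-\omega_d}{4F}+\frac{(d-1)\omega_d}{2F}\geq\frac F4.
\]
Let $m>0$ solve $m(m+d-2)=K/4$, and put $m'=m+d-2$. Then $m\geq\sqrt K/4$. Define
\[
 V(r)=\Bigl(\frac r\delta\Bigr)^{1/(4d)}\quad(r\leq\delta),\qquad
 V(r)=\frac{m'(r/\delta)^m+m(r/\delta)^{-m'}}{m+m'}\quad(r\geq\delta).
\]
On both intervals $r^2V''+(d-1)rV'\leq\widetilde KV/4$. At $r=\delta$ the function $V$ is continuous and $V'$ jumps downward. Hence $\overline v=V(r)F(\omega)/V(\sigma)$ is a supersolution in $H^1(U)$, and it is at least one on the roof. At $x_*=\frac\delta2e_n$ we have $\underline u\geq c\delta e^{-\mu}$ and $\overline v\leq2\sqrt2(\delta/\sigma)^m$.
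\end{proof}

\subsection{Tapered traps at the critical exponent}

Straight traps of width $2\delta$ and large strength need $K\delta\geq c$, so their cost $\int_UK^d\dx$ does not tend to zero. At the critical exponent we therefore cannot combine infinitely many of them. A tapered tube does better, because at each point its roof only has to offset the loss accumulated along the tube up to that point.

\begin{lem}\label{lem:horn}
Let $1/p+1/q=1/d$, and let $N,Z\geq1$. There are traps of strength $Z$ and arbitrarily small width such that
\[
 c_nK^{-d/q}\Id\leq a\leq C_nK^{d/p}\Id,\qquad\int_UK^d\dx\leq C_nN^{-d},
\]
for a smooth function $K=K(x_1)\geq1$.
\end{lem}

\begin{proof}
The constant $C_*\geq1$ will depend only on $n$, and $\xi_0$ will be chosen large at the end. Put
\[
 \xi=\xi_0e^{N(x_1+1/2)},\qquad K=(C_*\xi)^2,\qquad\delta=\frac1{C_*N\xi^2},\qquad\lambda=K^{-d/q},
\]
and $\sigma=2\delta$. Since $K\delta=C_*/N$, the integral bound holds. We use the coordinates $\xi\in(\xi_0,e^N\xi_0)$ and $z=y/\delta=\rho\omega$, where $0<\rho<2$. Let $\widetilde K=1$ for $\rho<1$ and $\widetilde K=K$ for $\rho>1$, and define $a$ by
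\[
 a\nabla f\cdot\nabla f=\lambda\delta^{-2}\bigl(f_\xi^2+f_\rho^2+\widetilde K\rho^{-2}|\nabla_\omega f|^2\bigr).
\]
Here $\nabla_zf=\delta\nabla_yf$ and $\delta^{-2}f_\xi^2=K(\partial_1f+\delta'z\cdot\nabla_yf)^2$, where $|\delta'|=2N\delta\leq1/4$ for large $\xi_0$. Since $\lambda K=K^{d/p}$, the ellipticity bounds follow.

The Jacobian is $\delta^d/(N\xi)$, and $\lambda\delta^{d-2}/(N\xi)$ is a multiple of $\xi^b$ with $|b|\leq2d$. The equation thus becomes $\cM f=0$, where
\[
 \cM=\partial_\xi^2+\frac b\xi\partial_\xi+\partial_\rho^2+\frac{d-1}\rho\partial_\rho+\frac{\widetilde K}{\rho^2}\Delta_\omega.
\]
Put $\eps=e^{-N}/2$ and
\[
 \underline u=(\min\delta)\,e^{-(\nu+\eps)\xi}\phi(z).
\]
For large $\xi_0$ we have $\cM\underline u\geq0$ in $\{\rho<1\}$. Thus $\underline u$ is a subsolution, it vanishes on the roof, and $\underline u\leq\delta z_d=x_n$.

For the supersolution, consider the sector $\{\rho<1+\eta,\ \omega_d>-\eta\}$. Its first Dirichlet eigenfunction has the form $V(\rho)\psi(\omega)$, where $-\Delta_\omega\psi=\mu\psi$ and $V$ is given by a Bessel function. As $\eta\downarrow0$, we have $\mu\to d-1$ and the eigenvalue tends to $\nu^2$. Fix $\eta$ so that $\mu\geq1/2$ and the eigenvalue is at least $(\nu-\eps/2)^2$. Normalize $\psi\geq1$ on the closed upper hemisphere. Modify $V$ for $\rho>1$ so that it is smooth and positive on $(0,2]$. These choices do not depend on $\xi_0$. With $\nu_+=\nu+3$, set
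\[
 W_1=e^{-2\xi_0-(\nu-\eps)\xi}V(\rho),\qquad
 W_2=4e^{-\nu_+\xi}\bigl(\cosh(\nu_+\xi(\rho-1)_+)-1\bigr),
\]
and $\overline v=(W_1+W_2)\psi$. This function lies in $H^1(U)$ and is $C^1$ across $\rho=1$. On the roof, $\overline v\geq2(1-e^{-\nu_+\xi})^2\geq1$.

For $\rho<1$ we have $W_2=0$ and, for large $\xi_0$,
\[
 \cM\overline v\leq\bigl((\nu-\eps)^2+|b|\nu/\xi-(\nu-\eps/2)^2\bigr)\overline v\leq0.
\]
For $1<\rho<2$ the angular term acts as multiplication by $-K\mu\rho^{-2}\leq-K/8$. The other terms of $\cM(W_1\psi)$ are bounded by $C(n,N)W_1\psi$. Hence $\cM(W_1\psi)\leq-KW_1\psi/16$ for large $\xi_0$. The nonangular terms of $\cM(W_2\psi)$ are bounded by $C_n\xi^2(W_2+4e^{-\nu_+\xi})\psi$. We fix $C_*$ with $C_*^2\geq8C_n$. Then $\cM(W_2\psi)\leq Ke^{-\nu_+\xi}\psi/2$, and
\[
 \cM\overline v\leq\frac K{16}\bigl(8e^{-(\nu+3)\xi}-W_1\bigr)\psi\leq0
\]
as soon as $8e^{-\xi_0}\leq\min_{[1,2]}V$. Thus $\overline v$ is a supersolution.

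At the point with $x_1=0$ and $z=e_d/2$ we have $2\eps\xi\leq\xi_0$. Consequently
\[
 \underline u/\overline v\geq c(n,N)\,\xi_0^{-2}e^{2\xi_0-2\eps\xi}\geq c(n,N)\,\xi_0^{-2}e^{\xi_0}.
\]
As $\xi_0\to\infty$, this ratio tends to infinity and the width tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

We make each trap scalar by Lemma~\ref{lem:scalar} and put $w=1$ outside the traps. In (i) and (ii) we use traps $U_i$, $i\geq2$, with widths at most $2^{-i-2}$ and strengths tending to infinity. Translated by $2^{-i}e_2$, they are disjoint, lie in $Q^+$, and accumulate only on the boundary. Their points $x_*$ tend to the origin. By \eqref{eq:trapped}, $u/v$ is then unbounded in every neighborhood of the origin, and it remains to estimate the coefficient.

(i) After increasing $p$ and $q$ we may assume that $1/p+1/q=1/d$. Take $U_i$ from Lemma~\ref{lem:horn} with $N=Z=i$. If $p<\infty$, then
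\[
 \int_Qw^p\dx\leq1+C\sum_ii^{-d}<\infty.
\]
If $p=\infty$, then $w$ is bounded. The same reasoning gives $w^{-1}\in\mathrm L^q(Q)$.

(ii) In Lemma~\ref{lem:straight} take $\sigma=2\delta$ and $K=C_*/\delta$, with $C_*=C_*(n)$ large. For small $\delta$ the strength is at least $\exp(\delta^{-1/2})$. Put $\alpha_1=s+d/(2p)$ and $\alpha_2=t+d/(2q)$, so that $\alpha_1+\alpha_2=1-\theta$, and define
\[
 \beta=(C_*\delta^{1-2\theta})^{1/4},\qquad\Lambda=\beta^2\delta^{-2\alpha_1},\qquad\lambda=\beta^{-2}\delta^{2\alpha_2}.
\]
Then $\Lambda/\lambda=K$. For a single trap, $w\leq1+C\Lambda\mathbf 1_U$ and $w^{-1}\leq1+C\lambda^{-1}\mathbf 1_U$.

The numbers $|U\cap T|/|T|$, for $T\in\cT_k$, have mean at most $C\delta^d$ and maximum at most $C\min\{1,\delta/h_k\}^d$. By \eqref{eq:averages},
\[
 X_k\leq h_k^s+C\Lambda^{1/2}\delta^{d/(2p)}h_k^s\min\{1,\delta/h_k\}^{d(p-1)/(2p)}.
\]
Since $\alpha_1<1\leq d/2$, we have $0<s<d(p-1)/(2p)$. Summation gives
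\[
 \sum_kX_k\leq C(1+\Lambda^{1/2}\delta^{\alpha_1})=C(1+\beta),
\]
and the same bound holds for $\sum_kY_k$. For several traps, Minkowski's inequality and the subadditivity of the square root give
\begin{equation}\label{eq:cost}
 \Theta_a(Q)\leq C\Bigl(1+\sum_i\beta_i\Bigr)^4.
\end{equation}
If $\theta<1/2$ and $\delta_i$ decreases geometrically, this is finite. Condition \eqref{eq:basic} holds as well, since $(\Lambda+\lambda^{-1})\delta^d\leq2\beta^2$.

(iii) Use one trap from (ii). By \eqref{eq:reference} and \eqref{eq:trapped}, $H(a)\geq\frac14\exp(\delta^{-1/2})$. For $\theta\geq1/2$, \eqref{eq:cost} gives $\Theta_a(Q)\leq C\delta^{1-2\theta}$. If $\theta=1/2$, let $\delta\downarrow0$. If $\theta>1/2$, choose $\delta$ so that $C\delta^{1-2\theta}$ equals the prescribed bound. When $s=t=0$, the same choices give directly $\mathcal K_a(Q)\leq(1+C\beta^2)^2\leq C\delta^{1-2\theta}$, and we conclude in the same way.

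(iv) In Lemma~\ref{lem:straight} take $\lambda=1$, $\sigma=1/8$ and $\delta=1/K$. For large $K$ the strength is at least $\exp(c\sqrt K\log K)$, and $c\leq w\leq CK$. Multiply $w$ by a constant, rename $K$, and apply \eqref{eq:reference} and \eqref{eq:trapped}.\qed

\end{document}
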